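\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Brezis--Nirenberg problem in dimension six]
{Infinitely many solutions for the Brezis--Nirenberg problem in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brezis--Nirenberg problem has sign-changing solutions of arbitrarily large energy on every smooth bounded domain of $\R^6$ and for every positive value of the parameter. Six is the borderline dimension for the compactness method of Devillanova and Solimini. Our solutions contain a large number of clusters of bubbles, and they converge weakly in $L^2$ to a solution of an obstacle problem.
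\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find infinitely many solutions of the Brezis--Nirenberg problem
\begin{equation}\label{eq-BN}
\left\{\begin{array}{ll}
-\Delta u=|u|^{\frac{4}{N-2}}u+\lambda u&\quad\text{in }\Omega,\\
u=0&\quad\text{on }\partial\Omega,
\end{array}\right.
\end{equation}
in the borderline dimension $N=6$. Here $\Omega\subset\R^N$ is a smooth bounded domain and $\lambda>0$ is fixed.

Brezis and Nirenberg \cite{BN} found a positive solution when $N\ge4$ and $\lambda$ lies below the first Dirichlet eigenvalue. A nontrivial solution is now known to exist for all $N\geq4$ and $\lambda>0$; see \cite{CFP,HLWW}. For $N\ge7$, Devillanova and Solimini \cite{DS} showed that there are infinitely many solutions for every $\lambda>0$, and Schechter and Zou \cite{SZ} showed that infinitely many of them change sign. The method of \cite{DS} was carried over to the $p$-Laplacian by Cao, Peng and Yan \cite{CPY}, and to the spectral fractional Laplacian $(-\Delta)^s$ by Choi and Seok \cite{CS}, under the conditions $N>p^2+p$ and $N>6s$ respectively. All these works rest on the compactness of bounded sequences of solutions of subcritical problems.

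The restriction on $N$ cannot be removed within that method. If it could, there would be radial sign-changing solutions in a ball for every $\lambda>0$, and Atkinson, Brezis and Peletier \cite{ABP} proved that there are none when $N=4,5,6$ and $\lambda$ is small. For $N\le 6$, infinitely many solutions have been obtained in symmetric domains, by Fortunato and Jannelli \cite{FJ} for $N\geq4$ and by Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. In general domains, variational methods give a finite number of solutions \cite{DS2,CW}, and gluing methods give solutions for $\lambda$ near special values; see \cite{PV,LVWW,NPW}. Whether a general domain carries infinitely many sign-changing solutions, with arbitrarily large energy, is asked in \cite[Open questions 2 and 4]{LVWW}. We answer this question in dimension six.

\begin{thm}\label{thm-main}
Let $\Omega\subset\R^6$ be a smooth bounded domain and let $\lambda>0$. Then \eqref{eq-BN} has a sequence of sign-changing classical solutions $u_k$ with $\int_\Omega|\nabla u_k|^2\to\infty$.
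\end{thm}

\noindent No symmetry or nondegeneracy is assumed, and no value of $\lambda$ is excluded. Thus the theorem of Devillanova and Solimini remains true at its endpoint, although the compactness behind it fails. We do not treat $N\leq5$ or the fractional problem.

Dimension six has a difficulty of its own. A negative bubble of scale $\mu$, placed where a background function has the value $s>0$, changes the energy by two terms of orders $s\mu^{(N-2)/2}$ and $\lambda\mu^2$. These compete exactly when $N=6$, and their sum is then a multiple of $(s-\lambda/2)\mu^2$. Gluing bubbles to a given solution therefore requires information on its size and on its degeneracy, which is not available for an arbitrary $\lambda$. We avoid this by using no background solution at all. The bubbles create their own background, which solves an obstacle problem whose height we are free to choose.

\begin{thm}\label{thm-limit}
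Let $\Omega$ and $\lambda$ be as in Theorem \ref{thm-main}. For every sufficiently large $m$ there is a solution $u_*\in H^1_0(\Omega)\cap H^2(\Omega)$ of
\begin{equation}\label{eq-obstacle}
-\Delta u_*=(u_*^2+\lambda u_*)\one_{\{u_*<m\}},\qquad 0\le u_*\le m,
\end{equation}
whose contact set $\{u_*=m\}$ has nonempty interior, and there are sign-changing classical solutions $u_k$ of \eqref{eq-BN} such that $\int_\Omega|\nabla u_k|^2\to\infty$ and $u_k\rightharpoonup u_*$ weakly in $L^2(\Omega)$.
\end{thm}

\noindent The solution $u_k$ contains a number of order $k^4$ of clusters, which fill the contact set. Each cluster consists of one negative bubble and $k-1$ positive ones. It is a conformal image of the crown of del Pino, Musso, Pacard and Pistoia \cite{DMPP}, with one small bubble replaced by the background. The background is not of Yamabe type, and the mismatch makes the cluster behave like a point charge of fixed strength. We locate these charges by maximizing their energy.

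Several ideas come from earlier work. Crowns were used as building blocks for \eqref{eq-BN} in \cite{SWY,NPW}. Their nondegeneracy is due to Musso and Wei \cite{MW}; we need a version that is uniform in $k$, and prove it directly for the limiting discrete energy. The use of the number of bubbles as a large parameter goes back to Wei and Yan \cite{WY}. Extremizing over the positions of many bumps in order to dispense with symmetry appears in Cerami, Passaseo and Solimini \cite{CPS}, and in the work of Chu and Stern \cite{ChS} on minimal surface doublings. An obstacle problem arises in a similar way as the limit of many Ginzburg--Landau vortices \cite{SS}. Our proof that the clusters stay apart adapts an argument of Lieb for Coulomb systems; see \cite[Theorem 4.5]{Ro}.

In Section 2 we study the obstacle problem and the discrete energy of a crown. Section 3 fixes the setting and outlines the proof. Section 4 constructs one cluster and expands its energy in $C^2$. Section 5 reduces the problem to the positions and orientations of the clusters, and Section 6 finishes the proofs. Two nondegeneracy lemmas are proved in the appendices.

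\bigskip
\noindent\textbf{Notations.}

\medskip
\noindent - From now on $N=6$, $g(t)=\lambda t+|t|t$, $F(t)=\int_0^tg$ and $I(u)=\int_\Omega\frac12|\nabla u|^2-F(u)$.

\noindent - $\|u\|_p$ is the $L^p$ norm, $\|u\|=\|\nabla u\|_2$, and $\|\cdot\|_{-1}$ is the dual norm. We put $[u]_D=(\fint_D|u|^3)^{1/3}$.

\noindent - $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $\Gamma(x)=\Gamma(|x|)=(4|\mathbb S^5||x|^4)^{-1}$ is the fundamental solution of $-\Delta$.

\noindent - A Killing field is a vector field $x\mapsto b+Ax$ with $A$ skew-symmetric.

\noindent - The constants $C,c>0$ are independent of $k$, and $C_0$ denotes absolute constants. All of them may change from line to line. We write $a\sim b$ if $cb\le a\le Cb$. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in the remaining variables.

\section{Mathematical framework and preliminary lemmas}

\subsection{The obstacle problem}
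The substitution $u\mapsto m^{-1}u(m^{-1/2}\,\cdot)$ replaces $(\Omega,\lambda,m)$ by $(m^{1/2}\Omega,\lambda/m,1)$. We make it once and for all and keep the names $\Omega$ and $\lambda$. The obstacle now has height $1$, and both $\lambda$ and the curvatures of $\partial\Omega$ are small when $m$ is large.

\begin{prop}\label{prop-obstacle}
If $m$ is large, there is $u_*\in H^1_0(\Omega)\cap\bigcap_{p<\infty}W^{2,p}(\Omega)$ with $0\le u_*\le1$ such that
\[
-\Delta u_*=g(u_*)-\rho_*,\qquad \rho_*=g(1)\one_K,\qquad K=\{u_*=1\}\subset\{d>1\},
\]
and $\operatorname{int}K\neq\emptyset$. Moreover, given $\beta\in[0,3]$, there are $X_1,\dots,X_n\in C_c^\infty(\operatorname{int}K;\R^6)$ such that the quadratic form
\[
L(v)=L_0(v)+\sum_{a=1}^n\Big(g(1)\int_\Omega v\dv X_a\Big)^2,\qquad
L_0(v)=\int_\Omega|\nabla v|^2-(g'(u_*)+\beta\rho_*)v^2,
\]
defines an isomorphism $L:H^1_0(\Omega)\to H^{-1}(\Omega)$ which satisfies
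\begin{equation}\label{eq-Linv}
\langle\varsigma,L^{-1}\varsigma\rangle\ge c\|\varsigma\|_{-1}^2-C\langle\varsigma,u_*\rangle^2\qquad\text{for all }\varsigma\in H^{-1}(\Omega).
\end{equation}
\end{prop}

\begin{proof}
For $|\alpha|<1/6$ let $v_\alpha$ be the increasing solution of
\[
(v')^2=\tfrac23(1-v^3)+2\alpha(1-v),\qquad v(0)=0.
\]
It reaches the value $1$, with zero slope, at a point $l_\alpha\in(1,\infty)$, and we extend it by $1$. Then $-v_\alpha''=v_\alpha^2+\alpha$ on $(0,l_\alpha)$, and $v_\alpha$ is nondecreasing in $\alpha$. The function $v_0'$ is positive on $[0,l_0)$ and is annihilated by $-\partial^2-2v_0$. Pairing it with the first Dirichlet eigenfunction of this operator on $(0,l_0)$, we see that the first eigenvalue is positive. By continuity we can fix $\alpha>0$ such that
\begin{equation}\label{eq-layer}
\int_0^{l_{-\alpha}}\big(2v_\alpha+4\cdot\one_{[l_\alpha,l_{-\alpha}]}\big)\varphi^2\le(1-c)\int_0^{l_{-\alpha}}(\varphi')^2\qquad\text{for }\varphi\in H^1_0(0,l_{-\alpha}).
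\end{equation}

For large $m$ the set $K_0=\{d>l_{-\alpha}\}$ is nonempty and connected. Outside $K_0$ the function $d$ is smooth and $\lambda+|\Delta d|=O(m^{-1/2})$. Hence $u_\pm=v_{\pm\alpha}(d)\in C^{1,1}$ satisfy $u_-\le u_+$ and
\[
-\Delta u_-\le g(u_-)\ \text{ in }\Omega,\qquad-\Delta u_+\ge g(u_+)\ \text{ in }\{u_+<1\}.
\]
For $0\le v\le1$ let $\mathsf Tv$ minimize $\int\frac12|\nabla u|^2-g(v)u$ among $u\in H^1_0(\Omega)$ with $u\le1$. The map $\mathsf T$ preserves order and is bounded into each $W^{2,p}$, and $-\Delta\mathsf Tv=g(v)\one_{\{\mathsf Tv<1\}}$ almost everywhere; see \cite[Chapters II and IV]{KS}. The maximum principle gives $u_-\le\mathsf Tu_-$ and $\mathsf Tu_+\le u_+$. So $\mathsf T^ju_-$ increases to a fixed point $u_*\in[u_-,u_+]$. In particular $K_0\subset K\subset\{d\ge l_\alpha\}$.

Integrate \eqref{eq-layer} over the normal segments issuing from $\partial\Omega$. The Jacobian is $1+O(m^{-1/2})$ and $\beta g(1)\le4$. It follows that, for large $m$, the form $L_0$ is coercive on the functions that vanish on $K_0$.

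Let $(X_a)_{a\geq1}$ run through a countable $C^1$-dense subset of $C_c^\infty(K_0;\R^6)$, taking each element infinitely often. We claim that, for large $n$, the form $L$ is coercive on the hyperplane $\{\int_{K_0}v=0\}$. Otherwise there are $v_n$ in this hyperplane with $\|v_n\|=1$ and $L(v_n)\le1/n$, where $L$ is formed with $X_1,\dots,X_n$. A weak limit $v$ satisfies $\int v\dv X_a=0$ for all $a$. So $v$ is constant on $K_0$, and hence zero there. By Rellich's theorem $v\ne0$ and $L_0(v)\le0$, which is impossible.

Finally, testing the equation with $u_*$ gives $L(u_*)=-\int u_*^3-(1+\beta)\int\rho_*<0$. By the claim, there is no plane on which $L\le0$. Thus $L$ is positive on the $L$-orthogonal complement of $u_*$. It is coercive there, because it is a compact perturbation of $\|v\|^2$. This splitting gives the invertibility and \eqref{eq-Linv}.
\end{proof}

\subsection{Bubbles}
The functions
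\[
U_{\mu,\xi}(x)=\frac{24\mu^2}{(\mu^2+|x-\xi|^2)^2},\qquad U=U_{1,0},
\]
solve $-\Delta u=u^2$ in $\R^6$. We put $\kappa=\int U^2$, so that $\int U_{\mu,\xi}^2=\kappa\mu^2$. The solutions of $-\Delta\phi=2U\phi$ in $D^{1,2}(\R^6)$ are spanned by $Z_0=2U+x\cdot\nabla U$ and $Z_a=\partial_aU$, $1\le a\le6$; see \cite{Re,BE}. For $U_j=U_{\mu_j,\xi_j}$ we set
\[
\epsilon_{ij}=\frac{\mu_i^2\mu_j^2}{(\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2)^2}.
\]

\begin{lem}\label{lem-two}
Write $\epsilon=\epsilon_{ij}$. Then:
\begin{enumerate}[\rm(i)]
\item $\|U_iU_j\|_{3/2}\le C\epsilon|\log\epsilon|$;
\item $\int U_i^2U_j=24\kappa\epsilon+R(\epsilon)$, where $|(\epsilon\partial_\epsilon)^nR|\le C\epsilon^{3/2}$ for $n\le2$ and small $\epsilon$;
\item $\iint\Gamma(x-x')|U_i\phi|(x)|U_j\varphi|(x')\,dx\,dx'\le C\epsilon^{1/2}\|\phi\|_3\|\varphi\|_3$.
\end{enumerate}
\end{lem}

\begin{proof}
All quantities are M\"obius invariant. So we may take $U_i=U$ and $U_j=U_{\mu,0}$, with $\mu\ge1$ and $\mu+\mu^{-1}=\epsilon^{-1/2}$. Then (i) is a direct computation. Part (ii) follows from $|(\mu\partial_\mu)^n(U_{\mu,0}-24\mu^{-2})|\le C\mu^{-3}|x|$. By the Hardy--Littlewood--Sobolev inequality, the left side of (iii) is at most $C\|U\|_2\|U_{\mu,0}\|_6\|\phi\|_3\|\varphi\|_3$, and $\|U_{\mu,0}\|_6=C/\mu$.
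\end{proof}

\subsection{A perturbation lemma}
The following standard fact will be used repeatedly.

\begin{lem}\label{lem-crit}
Let $f$ be $C^2$ on a closed ball of radius $\varrho$ and center $X_0$ in a Hilbert space. Let $\mathsf A$ be a self-adjoint isomorphism with $\|\mathsf A^{-1}\|\le a$. Assume that $\|D^2f-\mathsf A\|\le\theta\le1/(2a)$ on the ball, and that $p=\nabla f(X_0)$ satisfies $2a\|p\|<\varrho$. Then $f$ has exactly one critical point $X$ in the ball, $\|X-X_0\|\le2a\|p\|$, and
\[
\big|f(X)-f(X_0)+\tfrac12\langle\mathsf A^{-1}p,p\rangle\big|\le C_0\theta a^2\|p\|^2.
\]
If $f$ is jointly $C^2$ in $X$ and a parameter $t$, then the critical value is $C^2$ in $t$. Its first two derivatives are $f_t$ and $f_{tt}-\langle(D^2f)^{-1}\nabla f_t,\nabla f_t\rangle$, evaluated at the critical point.
\end{lem}

\begin{proof}
The map $X\mapsto X-\mathsf A^{-1}\nabla f(X)$ is a contraction. The remaining assertions follow from Taylor's formula and the implicit function theorem.
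\end{proof}

\subsection{The discrete energy of a crown}\label{sub-model}
Let $k$ be large and $\vartheta_j=2\pi j/k$ for $j\in\{0,\dots,k-1\}$. Indices are read modulo $k$, and $|i-j|$ is the cyclic distance. Consider the space of $z=(a_j,b_j,c_j)_j\in(\R\times\R\times\R^5)^k$ with
\begin{equation}\label{eq-gauge}
b_0=0,\qquad c_0=0,\qquad\sum_jc_j\sin\vartheta_j=0,
\end{equation}
equipped with the norm
\[
\|z\|^2=\sum_j\big(a_j^2+k^2|b_{j+1}-b_j|^2+k^2|c_{j+1}-c_j|^2\big).
\]
A small $z$ determines weights $Q_j$ and points $P_j\in\mathbb S^6\subset\mathbb C\times\R^5$ by
\[
Q_j=Q_*(1+a_j),\qquad P_j=\big(\sqrt{1-|c_j|^2}\,e^{\mathrm i(\vartheta_j+b_j)},\,c_j\big),\qquad
Q_*^{-1}=\sum_{l=1}^{k-1}\sin^{-4}\frac{\pi l}k\sim k^4.
\]
With $D_{ij}=|P_i-P_j|/2\sim|i-j|/k$, define
\[
\Phi(z)=\frac1{Q_*}\Big(\sum_jQ_j-\sum_{i<j}\frac{Q_iQ_j}{D_{ij}^4}\Big),\qquad
\Phi^0(z)=\frac1{Q_*}\sum_{j\ge1}\frac{Q_0Q_j}{D_{0j}^4}.
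\]

\begin{lem}\label{lem-model}
There is $\ep_0>0$ such that the following holds for large $k$. On $\{\|z\|\le\ep_0\}$, each derivative of $\Phi$ of order at least two, and each derivative of $\Phi^0$ of order at least zero, is bounded independently of $k$. Moreover $\nabla\Phi(0)=0$ and $\|D^2\Phi(0)^{-1}\|\le C$.
\end{lem}

\noindent The proof is in Appendix A. We decrease $\ep_0$ so that Lemma \ref{lem-crit} applies to small $C^2$ perturbations of $\Phi$ on $\{\|z\|\le\ep_0\}$. For $\tau$ near $1$, let $\Phi(0)+E_k(\tau)$ be the critical value of $\Phi+(\tau-1)(1+a_0)$. Then $E_k(1)=0$, $E_k'(1)=1$, and each derivative of $E_k$ is bounded on a fixed interval about $1$. From now on $k$ runs along a subsequence on which $E_k\to E$ smoothly.

The energy of a cluster on a background of value $s$ will be given by
\begin{equation}\label{eq-Phis}
\Phi_s=\Phi+\big(s-\tfrac\lambda2-1\big)(1+a_0)-\big(s+\tfrac\lambda2-1\big)\Phi^0.
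\end{equation}
If $\lambda$ and $|s-1|$ are small, $\Phi_s$ has a unique critical point in $\{\|z\|\le\ep_0\}$, and its norm is less than $\ep_0/2$. Taking $(s+\frac\lambda2)Q_0$ as a new variable, we find that the critical value is
\begin{equation}\label{eq-tau}
\Phi(0)+E_k(\tau(s)),\qquad\text{where }\tau(s)=\frac{2s-\lambda}{2s+\lambda}.
\end{equation}
For small $\lambda>0$ we have $(E\circ\tau)'(1)>0$, and we may define
\begin{equation}\label{eq-eq}
e(s)=\frac{E(\tau(s))}{(E\circ\tau)'(1)},\qquad q=24\kappa\,(E\circ\tau)'(1)\,Q_*\sim k^{-4}.
\end{equation}
Then $e'(1)=1$ and $\beta:=-e''(1)=\frac4{2+\lambda}+O(\lambda)$. We now fix $m$ so large that $\lambda\le1$, $\beta\in[0,3]$ and Proposition \ref{prop-obstacle} holds, and we apply that proposition with this $\beta$. We keep $e$ on a neighborhood of $1$ and extend it smoothly to $\R$, with $\frac12\le e'\le2$ and with $e''$ and $e'''$ bounded.

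\section{Setting and ideas for the proof of Theorem \ref{thm-limit}}

Let $\delta>0$ be a small absolute constant, to be fixed in Section 6, and put
\[
r=\delta q^{1/6}\sim k^{-2/3},\qquad B=B_r(0),\qquad M=\Big\lfloor q^{-1}\int_\Omega\rho_*\Big\rfloor\sim k^4.
\]
Constants denoted by $C$ or $c$ may depend on $\Omega$, $\lambda$ and $\delta$. Let $\mathcal H$ be the space of harmonic functions in $L^3(B)$, with the norm $[h]=[h]_B$. For $h\in\mathcal H$ and $\omega\in H^1_0(B)$ define
\[
J(h,\omega)=\int_B\tfrac12|\nabla\omega|^2-F(h+\omega)+F(h).
\]
Take $M$ disjoint balls $B_i=B_r(x_i)\subset\Omega$. Every $u\in H^1_0(\Omega)$ splits orthogonally as $u=w+\sum_i\omega_i$, where $w$ is harmonic in each $B_i$ and $\omega_i\in H^1_0(B_i)$. After moving each ball to the origin we have
\begin{equation}\label{eq-split}
I(u)=I(w)+\sum_iJ(w|_{B_i},\omega_i).
\end{equation}

The proof has three steps, which we first describe informally. In Section 4 we let $\omega_i$ be a cluster and solve for all its parameters except its position and orientation. Up to a constant, its energy is approximately $q\,e(w(x_i))$. So the problem becomes that of finding critical points of
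\[
I(w)+q\sum_ie(w(x_i)).
\]
Here $w$ solves $-\Delta w=g(w)-q\sum_ie'(w(x_i))\delta_{x_i}$. At a maximum in the positions, each $x_i$ should lie where $w$ is largest. If the charges have the limiting density $\rho_*$, this is the obstacle problem for $u_*$.

The density $\rho_*$ is in general only a saddle point, because $L_0$ has many negative directions. In Section 5 we remove this obstruction. We write $x_i=y_i+\sum_at_aX_a(y_i)$, subtract $\frac12|t|^2$ from the energy, and solve for $t$ together with $w$. This replaces $L_0$ by $L$. The only remaining negative direction corresponds to a change of the total charge, which is fixed. So the reduced function of $y$ has a local maximum near $\rho_*$. The added term is harmless, since the force on each cluster vanishes at a critical point in $y$.

In Section 6 we show that a maximizer does not lie on the boundary of the admissible set. If two clusters were too close, we could raise the energy by moving one of them to a maximum point of a mollification of $w$.

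\section{A refined estimate for one cluster}

This section is devoted to the following result.

\begin{prop}\label{prop-cluster}
There is $\ep_1>0$ such that the following holds for large $k$. To each $h\in\mathcal H$ with $[h-1]<\ep_1$ one can associate $\omega=\omega[h]\in H^1_0(B)$ and $\ell=\ell[h]\in C_c^\infty(B)$ with these properties.
\begin{enumerate}[\rm(i)]
\item $-\Delta\omega=g(h+\omega)+\ell$ in $B$, the function $h+\omega$ changes sign, $\|\omega\|_2\le Ck^{-2}$ and $\|\omega\|_1=o(k^{-4})$.
\item The function $\mathcal G(h)=J(h,\omega[h])$ is $C^2$, and
\[
D\mathcal G(h)\dot h=-\int_B\big(g(h+\omega)-g(h)+\ell\big)\dot h,\qquad
\mathcal G(h)=\mathsf b_k+q\big(e(h(0))+\mathcal E(h)\big).
\]
Here $\mathsf b_k\sim k$ is a constant, and $\mathcal E$ tends to zero uniformly together with its first two derivatives.
\item If $\int_B\ell\,Y\cdot\nabla(h+\omega)=0$ for every Killing field $Y$, then $\ell=0$.
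\end{enumerate}
\end{prop}

We first describe the cluster. Let $\Pi:\mathbb S^6\setminus\{P_0\}\to\R\times\R^5$ be the stereographic projection from $P_0=(1,0)$. Then $1+|\Pi P_j|^2=D_{0j}^{-2}$ and $|\Pi P_i-\Pi P_j|=D_{ij}/(D_{0i}D_{0j})$. For $\|z\|\le\ep_0$ define $\zeta(z)=(\mu_j,\xi_j)_{0\le j<k}$ by
\[
\mu_0=(24Q_0)^{1/2},\quad\xi_0=0,\qquad\mu_j=\mu_0Q_j^{1/2}D_{0j}^{-2},\quad\xi_j=\mu_0\Pi P_j\quad(j\ge1).
\]
For distinct $i,j\ge1$ this gives
\begin{equation}\label{eq-dict}
\mu_j^2=\frac{24Q_0Q_j}{D_{0j}^4},\qquad
\frac{\mu_0^2\mu_j^2}{(\mu_0^2+|\xi_j|^2)^2}=Q_j,\qquad
\frac{\mu_i^2\mu_j^2}{|\xi_i-\xi_j|^4}=\frac{Q_iQ_j}{D_{ij}^4}.
\end{equation}
The last two quantities equal $\epsilon_{0j}$ and $\epsilon_{ij}$ up to factors $1+O(k^{-2})$. Thus
\begin{equation}\label{eq-sizes}
\mu_0\sim k^{-2},\quad\mu_j\sim k^{-2}|j|^{-2},\quad|\xi_j|\le Ck^{-1},\quad\epsilon_{0j}\sim k^{-4},\quad\epsilon_{ij}\sim k^{-4}|i-j|^{-4}.
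\end{equation}
In particular $\sum_{j\ge0}\mu_j^2\le Ck^{-4}$ and $\sum_{0\le i<j}\epsilon_{ij}\le Ck^{-3}$.

Let $\chi$ be a cut-off function at scale $r$, equal to $1$ on $B_{r/2}$ and supported in $B_{3r/4}$. Put $\sigma_0=-1$, $\sigma_j=1$ for $j\ge1$, and
\[
V_j=\chi U_j,\qquad W=\sum_j\sigma_jV_j,\qquad R_j=-\Delta V_j-V_j^2.
\]
Fix $\eta\in C_c^\infty(B_1;\R^7)$ with $\int\eta^aZ_b=\delta_{ab}$, and put $\eta_j=\mu_j^{-4}\eta((\cdot-\xi_j)/\mu_j)$. For $\omega\in H^1_0(B)$ and $\alpha\in(\R^7)^k$ consider the Lagrangian
\[
\Lambda(\zeta,h,\omega,\alpha)=J(h,\omega)-\sum_j\alpha_j\cdot\int_B\eta_j\,(h+\omega-\sigma_jU_j).
\]
We give $(\R^7)^k$ its Euclidean norm. The next lemma is proved in Appendix B.

\begin{lem}\label{lem-linear}
For large $k$ and $\|z\|\le\ep_0$ we have $\sum_j\int U_j\phi^2\le C\|\phi\|^2$ on $H^1_0(B)$. The self-adjoint operator on $H^1_0(B)\times(\R^7)^k$ defined by the form
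\[
\mathcal Q(\phi,\alpha)=\int_B|\nabla\phi|^2-2\sum_j\int_BU_j\phi^2-2\sum_j\alpha_j\cdot\int_B\eta_j\phi
\]
has an inverse of norm at most $C$.
\end{lem}

We need two derivatives of the reduced energy. The bubbles move by much more than their own size when $z$ varies, so we differentiate in coordinates that move with them. Fix $(z,h)$ with $\|z\|<\ep_0$ and $[h-1]\leq1$, and consider the line $(z+t\dot z,h+t\dot h)$, where $\|\dot z\|\le1$ and $[\dot h]\le1$. For $n=1,2$ we have, at $t=0$,
\begin{equation}\label{eq-motion}
|\partial_t^n\mu_j|\le C\mu_j,\qquad|\partial_t^n\xi_j|\le C(\mu_0+|\xi_j|),\qquad|\partial_t^n(\xi_i-\xi_j)|\le C|\xi_i-\xi_j|,
\end{equation}
the last one for $i,j\geq1$. Indeed, the definition of $\|\dot z\|$ gives $|\partial_t^n(P_i-P_j)|\le C|P_i-P_j|$ for all $i,j$, including $j=0$. The map $\Pi$ is an inversion centered at $P_0$. The last inequality therefore follows from the mean value theorem if $D_{ij}\le D_{0j}/2$, and from the second one otherwise.

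By \eqref{eq-motion} and Lipschitz extension there are vector fields $\Xi_1,\Xi_2$ with Lipschitz constant $C$, vanishing outside $B_{r/4}$, such that $\Xi_n(\xi_j)=\partial_t^n\xi_j$ for $j\ge1$. Since $|\xi_j|\le C\mu_0$ for $j$ near $k/2$, we also have $|\Xi_n(x)|\le C(\mu_0+|x|)$. Put $\psi_t=\mathrm{id}+t\Xi_1+\frac12t^2\Xi_2$. For a function $\varphi_t$ depending on the point of the line, write
\[
\varphi^{(n)}=\partial_t^n(\varphi_t\circ\psi_t)\big|_{t=0}.
\]
For all $j\geq0$ the first two derivatives of $\psi_t(x)-\xi_j$ at $t=0$ are $O(\mu_j+|x-\xi_j|)$. Let $\tilde h=1+|h|+|\dot h|$, which is bounded on the support of $\chi$. For $n\le2$ we obtain
\begin{equation}\label{eq-symbol}
|V_j^{(n)}|\le CV_j,\qquad|\eta_j^{(n)}|\le CU_j^2,\qquad|R_j^{(n)}|\le C\mu_j^2r^{-6},\qquad|h^{(n)}|\le C\tilde h.
\end{equation}

Next set
\[
S=\sum_jV_j,\qquad T=\tilde h+S-\max_jV_j,\qquad A=S+T.
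\]
For a real number $\phi$, which is held fixed when we differentiate in $t$, define
\begin{align*}
\Theta_0&=F(h+W)-F(h)-\sum_j\Big(F(V_j)+\sigma_jV_j^2\Big(h+\sum_{i\ne j}\sigma_iV_i\Big)\Big),\\
\Theta&=F(h+W+\phi)-F(h+W)-\sum_j\sigma_jV_j^2\phi.
\end{align*}

\begin{lem}\label{lem-pointwise}
We have $\|AT\|_{3/2}\le Cr^4$ and $\int_BST^2=o(k^{-4})$. Moreover,
\begin{gather*}
|\Theta_0^{(n)}|\le CST^2,\qquad|\Theta^{(n)}|\le C\big(AT|\phi|+A\phi^2+|\phi|^3\big)\qquad(n\le2),\\
|\partial_\phi\Theta^{(n)}|\le C\big(AT+A|\phi|+\phi^2\big)\qquad(n\le1).
\end{gather*}
\end{lem}

\begin{proof}
Let $S_2=\sum_{i\ne j}V_iV_j$. Then $S(S-\max_jV_j)\le S_2$, and therefore
\[
AT\le C(\tilde h^2+S+S_2),\qquad ST^2\le C(S+S_2^{3/2}).
\]
We have $\|\tilde h^2\|_{3/2}\le Cr^4$, $\|S\|_{3/2}\le Ck^{-4}\log k$ and $\|S\|_1\le Ck^{-4}r^2$. Lemma \ref{lem-two}(i) gives $\|S_2\|_{3/2}\le Ck^{-3}\log k$. Since $r^4\sim k^{-8/3}$, the first two assertions follow.

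For the pointwise bounds, fix $x$ and let $V_j(x)$ be the largest of the $V_i(x)$. Recall that $F''$ is Lipschitz and that $A\geq T\geq1$. By \eqref{eq-symbol} we always have
\[
|\Theta_0^{(n)}|\le CSA^2,\quad|\Theta^{(n)}|\le C(A^2|\phi|+A\phi^2+|\phi|^3),\quad|\partial_\phi\Theta^{(n)}|\le C(A^2+\phi^2)
\]
in the stated ranges of $n$. If $T+|\phi|\ge V_j/2$, then $A\le C(T+|\phi|)$ and the bounds on $\Theta$ follow. Otherwise $h+W=\sigma_j(V_j+b)$ with $|b^{(n)}|\le CT$, and both $h+W$ and $h+W+\phi$ have the sign $\sigma_j$. Then
\[
\Theta=\lambda\big((h+W)\phi+\tfrac12\phi^2\big)+\sigma_j\big((2V_jb+b^2)\phi+\tfrac13\phi^3\big)+(V_j+b)\phi^2-\sum_{i\ne j}\sigma_iV_i^2\phi,
\]
and every term obeys the bounds. In the same way, the bound on $\Theta_0$ is clear if $T\ge V_j/2$. Otherwise we use
\[
F(h+W)=F(V_j)+V_j^2b+\big(\lambda V_jb+\tfrac\lambda2b^2+V_jb^2+\tfrac13b^3\big).
\]
The bracket, the term $F(h)$ and the terms of $\Theta_0$ with index different from $j$ are all $O(ST^2)$, together with two derivatives.
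\end{proof}

\begin{lem}\label{lem-expansion}
Let $k$ be large, $\|z\|<\ep_0$, $[h-1]<1$ and $\zeta=\zeta(z)$. Then $\Lambda(\zeta,h,\cdot,\cdot)$ has a unique critical point $(\omega,\alpha)$ in a fixed small ball about $(W,0)$. It is nondegenerate, and $\|\omega-W\|+|\alpha|\le Cr^4$. The critical value $\mathcal K(\zeta,h)$ is $C^2$, and
\begin{equation}\label{eq-K}
\mathcal K(\zeta(z),h)=\frac k6\int_{\R^6}U^3+24\kappa Q_*\Phi_{h(0)}(z)+o(k^{-4}),
\end{equation}
where the remainder is $o(k^{-4})$ in $C^2$ with respect to $(z,h)$.
\end{lem}

\begin{proof}
Write $\omega=W+\phi$. Integration by parts gives
\begin{equation}\label{eq-Lam}
\begin{split}
\Lambda-J(h,W)={}&\int_B\Big(\tfrac12|\nabla\phi|^2+\sum_j\sigma_jR_j\phi-\Theta\Big)\\
&-\sum_j\alpha_j\cdot\int_B\eta_j\Big(\phi+h+\sum_{i\ne j}\sigma_iV_i\Big).
\end{split}
\end{equation}
Along the line considered above, replace $\phi$ by $\phi\circ\psi_t^{-1}$ and change variables by $\psi_t$. This turns \eqref{eq-Lam} into a $C^2$ function $\mathcal R(t,\mathsf X)$ of $t$ and $\mathsf X=(\phi,\alpha)$, and does not alter its critical values. The Jacobian and the coefficients of the Dirichlet integral have bounded $t$-derivatives. We have
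\begin{gather*}
\sum_j\|R_j^{(n)}\|_{3/2}\le Ck^{-4}r^{-2}\le Cr^4,\qquad
\sum_j\int_BU_j^2\Big(\tilde h+\sum_{i\ne j}V_i\Big)\le Ck^{-3}\leq Cr^4,\\
\int_BA\phi^2+\sum_j\Big(\int_BU_j^2|\phi|\Big)^2\le C\|\phi\|^2,
\end{gather*}
the last by Lemma \ref{lem-linear}. Together with \eqref{eq-symbol} and Lemma \ref{lem-pointwise}, these give, at $t=0$ and for $\|\mathsf X\|\le1$,
\begin{equation}\label{eq-Rest}
\begin{aligned}
|\partial_t^n\mathcal R|&\le C(r^4\|\mathsf X\|+\|\mathsf X\|^2)&&(n\le2),\\
\|\partial_t^n\nabla_{\mathsf X}\mathcal R\|&\le C(r^4+\|\mathsf X\|)&&(n\le1).
\end{aligned}
\end{equation}
Also $|g'(h+W+\phi)-2S|\le C(T+|\phi|)$, and both $T$ and $\sum_j(U_j-V_j)$ tend to zero in $L^3(B)$. So $D^2_{\mathsf X}\mathcal R$ differs from $\mathcal Q$ by at most $C\|\phi\|+o(1)$. Lemmas \ref{lem-linear} and \ref{lem-crit} give the critical point, with $\|\mathsf X\|\le Cr^4$. By \eqref{eq-Rest} and the derivative formulas of Lemma \ref{lem-crit}, the function $\mathcal K-J(h,W)$ and its first two derivatives along the line are $O(r^8)=o(k^{-4})$. Since the line is arbitrary, this is a $C^2$ estimate.

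It remains to expand
\begin{align*}
J(h,W)={}&\sum_j\int_B\Big(\tfrac16V_j^3-V_j^2\big(\sigma_jh+\tfrac\lambda2\big)\Big)-\frac12\sum_{i\ne j}\sigma_i\sigma_j\int_BV_j^2V_i\\
&+\frac12\sum_j\sigma_j\int_BR_jW-\int_B\Theta_0.
\end{align*}
Each of the following estimates holds with two derivatives along the line, by \eqref{eq-motion} and \eqref{eq-symbol}. The term containing $R_j$ is $O(k^{-8}r^{-4})$, and the last term is $o(k^{-4})$. On the support of $\chi$ we have $|(h-h(0))^{(n)}|\le C(\mu_0+|x|)/r$. So replacing $h$ by $h(0)$ costs $O(k^{-5}r^{-1})$. After that, replacing $V_j$ by $U_j$ and $B$ by $\R^6$ costs $O(k^{-8}r^{-2})$. Using Lemma \ref{lem-two}(ii) and $\sum_{i<j}\epsilon_{ij}^{3/2}\le Ck^{-9/2}$, we obtain
\[
J(h,W)=\frac k6\int U^3-\kappa\sum_j\mu_j^2\big(\sigma_jh(0)+\tfrac\lambda2\big)-24\kappa\sum_{i<j}\sigma_i\sigma_j\epsilon_{ij}+o(k^{-4}).
\]
Replacing the $\epsilon_{ij}$ by the quantities in \eqref{eq-dict} costs $O(k^{-5})$. In view of \eqref{eq-Phis}, the result is \eqref{eq-K}.
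\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-cluster}]
Let $\ep_1$ be small. By \eqref{eq-K} and Lemmas \ref{lem-crit} and \ref{lem-model}, the function $z\mapsto\mathcal K(\zeta(z),h)$ has a unique critical point with $\|z\|<\ep_0$. It lies within $o(1)$ of that of $\Phi_{h(0)}$. Let $(\omega,\alpha)$ be the corresponding critical point of $\Lambda$, and put $\ell=\sum_j\alpha_j\cdot\eta_j$ and $u=h+\omega$. The constraints in $\Lambda$ are satisfied, so $\mathcal G(h)=\mathcal K$. Part (ii) now follows from the derivative formulas of Lemma \ref{lem-crit}, together with \eqref{eq-tau} and \eqref{eq-eq}.

The equation in (i) is $\partial_\omega\Lambda=0$. The two norm bounds follow from \eqref{eq-sizes} and $\|\omega-W\|\le Cr^4$. Set $u^j(x)=\mu_j^2u(\xi_j+\mu_jx)$. Then, uniformly in $j$,
\begin{equation}\label{eq-L1}
\int_{B_1}|u^j-\sigma_jU|\le C\int_{B_{\mu_j}(\xi_j)}U_j^2|u-\sigma_jU_j|\le C(r^4+k^{-3})\to0.
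\end{equation}
In particular $u$ changes sign.

We turn to (iii). By nondegeneracy, $\mathcal K(\cdot,h)$ is defined in a full neighborhood of $\zeta=\zeta(z)$. The number $\int\eta_jU_j$ does not depend on $\zeta$, and $\int\eta_ju=\int\eta u^j$. Hence
\begin{equation}\label{eq-force}
\begin{split}
\mu_j(\partial_{\mu_j}\mathcal K,\partial_{\xi_j}\mathcal K)&=-\int(\alpha_j\cdot\eta)\,\big(2u^j+x\cdot\nabla u^j,\ \nabla u^j\big)\\
&=-\sigma_j\alpha_j+o(|\alpha_j|),
\end{split}
\end{equation}
where we integrated by parts and used \eqref{eq-L1}.

Let $\mathsf c(\xi)=2\xi''/(1+|\xi|^2)$ for $\xi=(\xi',\xi'')\in\R\times\R^5$. This is the $\R^5$ component of $\Pi^{-1}\xi$. By \eqref{eq-gauge}, the map $z\mapsto\zeta(z)$ parametrizes an open subset of
\[
\{\xi_0=0,\ \mathcal C(\zeta)=0\},\qquad\mathcal C(\zeta)=\sum_{j\ge1}\mathsf c\Big(\frac{\xi_j-\xi_0}{\mu_0}\Big)\sin\vartheta_j.
\]
For $\nu\in\R^5$ let $A_\nu\xi=(-\nu\cdot\xi'',\,\xi'\nu)$. The derivative of $\mathcal C$ under this infinitesimal rotation is
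\begin{equation}\label{eq-rot}
\nu\sum_j\sqrt{1-|c_j|^2}\,\sin(\vartheta_j+b_j)\sin\vartheta_j=\big(\tfrac12+o(1)\big)k\nu,
\end{equation}
because $|b_j|+|c_j|\le Ck^{-1/2}$. So the constraints $\xi_0=0$ and $\mathcal C=0$ are independent, and there are multipliers $\nu_0\in\R^6$ and $\nu\in\R^5$ with
\[
d_\zeta\mathcal K=\nu_0\cdot d\xi_0+\nu\cdot d\mathcal C.
\]
The function $\mathcal C$ is translation invariant. So \eqref{eq-force} and the hypothesis of (iii) give $\nu_0=\sum_j\partial_{\xi_j}\mathcal K=-\int\ell\nabla u=0$. Since $\nabla\mathsf c$ and $\xi\cdot\nabla\mathsf c$ are bounded and $\mu_j\le C\mu_0$, formula \eqref{eq-force} then yields $\sum_j|\alpha_j|\le Ck|\nu|$. Now take $Y(x)=A_\nu x$. We get
\begin{align*}
0=-\int\ell\,Y\cdot\nabla u&=\sum_jA_\nu\xi_j\cdot\partial_{\xi_j}\mathcal K-\sum_j\int(\alpha_j\cdot\eta)\,A_\nu x\cdot\nabla u^j\\
&=\big(\tfrac12+o(1)\big)k|\nu|^2+o\Big(|\nu|\sum_j|\alpha_j|\Big).
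\end{align*}
Here we used \eqref{eq-rot} for the first sum, and \eqref{eq-L1} and the radial symmetry of $U$ for the second. Thus $\nu=0$, and so $\alpha=0$ and $\ell=0$.
\end{proof}

\section{Reduction and integral estimates for many clusters}

Multiply $\mathcal E$ by a fixed cut-off function of $[h-1]^3$. We obtain a $C^2$ function $\tilde{\mathcal E}$ on all of $\mathcal H$ which equals $\mathcal E$ for $[h-1]\le\ep_1/2$, and which tends to zero uniformly together with two derivatives.

Consider disjoint balls $B_i=B_r(x_i)\subset\Omega$ and rotations $O_i\in SO(6)$, for $1\le i\le M$. For $w\in H^1_0(\Omega)$, let $\pi w$ be obtained by replacing $w$ in each $B_i$ by the harmonic extension of its boundary values. The map $\pi$ is an orthogonal projection in $H^1_0(\Omega)$. Let $\mathsf s_x$ be the uniform probability measure on $\partial B_r(x)$, and put
\[
h_i(w)=(\pi w)(x_i+O_i\,\cdot)\in\mathcal H,\qquad w_i=h_i(w)(0)=\int w\,d\mathsf s_{x_i}.
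\]
Guided by \eqref{eq-split}, we define
\[
\mathcal F(w;x,O)=\int_\Omega\Big(\tfrac12|\nabla w|^2-F(\pi w)\Big)+q\sum_i\Big(e(w_i)+\tilde{\mathcal E}(h_i(w))\Big).
\]
A critical point $w$ of $\mathcal F(\cdot;x,O)$ is harmonic in each $B_i$. Outside the closed balls it solves $-\Delta w=g(w)$, and it is $C^2$ there by the Brezis--Kato theorem \cite{BK}. So its stress tensor
\[
\mathbb T(w)=\nabla w\otimes\nabla w-\big(\tfrac12|\nabla w|^2-F(w)\big)\mathrm{Id}
\]
is divergence free there. The balls $B_{3r}(x_i)$ will always be disjoint. For a Killing field $Y$ we write $\mathfrak f_i(Y)$ for the outward flux of $\mathbb T(w)Y$ through $\partial B_{2r}(x_i)$.

For $y=(y_1,\dots,y_M)$ put
\[
\rho_y=\frac q{|B|}\sum_i\one_{B_r(y_i)},\qquad\varsigma_y=e'(u_*)\rho_y-\rho_*=e'(u_*)(\rho_y-\rho_*).
\]
Given a small $\gamma>0$, the admissible set is the compact set
\[
\mathcal A=\big\{y:\ d(y_i)\ge1,\quad|y_i-y_j|\ge10r\ \ (i\ne j),\quad\|\varsigma_y\|_{-1}\le\gamma\big\}.
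\]
On $\mathcal A$ we have $\rho_y\le C_0\delta^{-6}$ and $\|\rho_y-\rho_*\|_{-1}\sim\|\varsigma_y\|_{-1}$.

For small $t\in\R^n$ let $X_t=\sum_at_aX_a$ and $\Psi_t=\mathrm{id}+X_t$. The clusters will be centered at $x_i=\Psi_t(y_i)$. To differentiate in $t$ we again use moving coordinates. A \emph{frame} for $y$ is a finite subset $\mathcal Y$ of $\{d\ge1\}$ which contains all the $y_i$, and whose points are at mutual distance at least $10r$. Fix $\chi_0\in C_c^\infty(B_3)$ with $\chi_0=1$ on $B_2$, and set
\[
\tilde X_a=X_a+\sum_{p\in\mathcal Y}\chi_0\Big(\frac{\cdot-p}r\Big)\big(X_a(p)-X_a\big),\qquad\tilde\Psi_t=\mathrm{id}+\sum_at_a\tilde X_a.
\]
Then $|D\tilde X_a|\le C$ and $|\tilde X_a-X_a|\le Cr$, and for large $k$ the $\tilde X_a$ are supported in a fixed compact subset of $\operatorname{int}K$. The map $\tilde\Psi_t$ acts on $B_{2r}(p)$ as a translation for each $p\in\mathcal Y$, and $u_*\circ\tilde\Psi_t=u_*$. Define
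\[
\mathcal F_y(v,t)=\mathcal F\big(v\circ\tilde\Psi_t^{-1};\Psi_t(y),O\big)-\tfrac12|t|^2.
\]

\begin{prop}\label{prop-reduction}
Let $\gamma$ be small and $k$ large. For $y\in\mathcal A$, $O\in SO(6)^M$ and any frame, $\mathcal F_y$ has a unique critical point $(v,t)$ in a fixed neighborhood of $(u_*,0)$. The function $w=v\circ\tilde\Psi_t^{-1}$, the vector $t$ and the critical value $\mathcal V(y,O)$ do not depend on the frame. Moreover:
\begin{enumerate}[\rm(i)]
\item $\|w-u_*\|+|t|\le C\|\varsigma_y\|_{-1}+o(1)$;
\item with $\mathcal V_*=I(u_*)+e(1)\int\rho_*$, we have
\[
\mathcal V_*-C\|\varsigma_y\|_{-1}-o(1)\le\mathcal V(y,O)\le\mathcal V_*-c\|\varsigma_y\|_{-1}^2+o(1);
\]
\item $\mathcal V$ is continuous, and if it has a local maximum at $(y,O)$ with $y$ in the interior of $\mathcal A$, then $\mathfrak f_i(Y)=0$ for all $i$ and all Killing fields $Y$.
\end{enumerate}
\end{prop}

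We compare the Hessian of $\mathcal F_y$ with the operator $\mathsf A$ on $H^1_0(\Omega)\times\R^n$ given by the form
\[
\mathsf A(v,t)=L_0(v)-2g(1)\int_\Omega v\dv X_t-|t|^2.
\]
Eliminating $t$ from this form produces $L$. So $\mathsf A$ is invertible, $\mathsf A^{-1}-\mathrm{Id}$ is compact, and
\begin{equation}\label{eq-Schur}
\big\langle\mathsf A^{-1}(\varsigma,0),(\varsigma,0)\big\rangle=\langle\varsigma,L^{-1}\varsigma\rangle.
\end{equation}

\begin{lem}\label{lem-hessian}
The function $\mathcal F_y$ is $C^2$ near $(u_*,0)$. There is a modulus of continuity $\varpi$, independent of $k$, such that
\begin{gather*}
\mathcal F_y(u_*,0)=I(u_*)+\int_\Omega\rho_ye(u_*)+o(1),\qquad\nabla\mathcal F_y(u_*,0)=(\varsigma_y,0)+o(1),\\
\|D^2\mathcal F_y(v,t)-\mathsf A\|\le C(\|v-u_*\|+|t|)+\varpi(\|\varsigma_y\|_{-1})+o(1).
\end{gather*}
\end{lem}

\begin{proof}
In this proof $\pi$, $h_i$ and $v_i$ refer to the balls $B_r(y_i)$. After a change of variables,
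\[
\mathcal F_y(v,t)=\int_\Omega\Big(\tfrac12\mathsf a_t\nabla v\cdot\nabla v-\mathsf j_tF(\pi v)\Big)+\int_\Omega\rho_ye(\hat v)+q\sum_i\tilde{\mathcal E}(h_i(v))-\tfrac12|t|^2.
\]
Here $\hat v=v_i$ on $B_r(y_i)$, $\mathsf j_t=\det D\tilde\Psi_t$ and $\mathsf a_t=\mathsf j_t(D\tilde\Psi_t)^{-1}(D\tilde\Psi_t)^{-T}$. The $t$-derivatives of $\mathsf a_t$ and $\mathsf j_t$ are bounded, and they are supported where $u_*=\pi u_*=1$. Also $\int_\Omega\mathsf j_t$ is constant.

Let $D$ be the union of the balls. Poincar\'e's inequality and the boundedness of $\Delta u_*$ give
\begin{gather*}
\|\pi\phi-\phi\|_2+\|\hat\phi-\phi\|_{L^2(D)}\le Cr\|\phi\|,\qquad\|\hat\phi\|_{L^3(D)}\le C\|\phi\|,\\
\|\pi u_*-u_*\|+\|\hat u_*-u_*\|_{L^\infty(D)}\le Cr.
\end{gather*}
By H\"older's inequality, $q\sum_i[h_i(\phi)]^l\le C\|\phi\|^l$ for $l=0,1,2$. So the term containing $\tilde{\mathcal E}$ is $o(1)$ in $C^2$. The first two assertions now follow from the equation for $u_*$.

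Since $g'$ and $e''$ are Lipschitz, the second derivative in $v$, in the direction $\phi$, equals
\[
\int_\Omega|\nabla\phi|^2-g'(u_*)\phi^2+\rho_ye''(u_*)\phi^2
\]
up to an error $(C\|v-u_*\|+C|t|+o(1))\|\phi\|^2$. The function $\rho_y-\rho_*$ is bounded in $L^\infty$, and its $H^{-1}$ norm is at most $C\|\varsigma_y\|_{-1}$. By Rellich's theorem we may replace $\rho_y$ by $\rho_*$ at the cost of $\varpi(\|\varsigma_y\|_{-1})\|\phi\|^2$, and this gives $L_0(\phi)$. Up to errors of the same kind, the mixed derivative is
\[
-g(1)\int_\Omega\pi\phi\,\dv\tilde X_a=-g(1)\int_\Omega\phi\dv X_a+O(r\|\phi\|),
\]
as one sees by integrating by parts twice, and the second derivative in $t$ is $-\mathrm{Id}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reduction}]
Lemmas \ref{lem-hessian} and \ref{lem-crit} give a unique critical point, which is nondegenerate and satisfies (i). Criticality in $v$ means that $w$ is critical for $\mathcal F(\cdot;x,O)$. Given this, deform $w$ by the flow of a compactly supported field $\tilde Y$ which equals a Killing field $Y_i$ on each $B_{2r}(x_i)$, and move the balls and the rotations along with it. The derivative of $\mathcal F$ is
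\begin{equation}\label{eq-flux}
-\int_{\Omega\setminus\bigcup_iB_{2r}(x_i)}\mathbb T(w):D\tilde Y=\sum_i\mathfrak f_i(Y_i).
\end{equation}
Thus criticality in $t$ reads $t_a=\sum_i\mathfrak f_i(X_a(y_i))$, a condition that does not involve the frame. Since $u_*\circ\tilde\Psi_t=u_*$, the norms $\|w-u_*\|$ and $\|v-u_*\|$ are comparable in every frame. For small $\gamma$, uniqueness therefore gives the independence of the frame.

Let $(y',O')$ be close to $(y,O)$. Using $\chi_0$, modify $\tilde\Psi_t$ so that on $B_{2r}(y_i)$ it becomes the rigid motion
\[
\xi\mapsto\Psi_t(y_i')+O_i'O_i^{-1}(\xi-y_i).
\]
In these coordinates the functional for $(y',O')$ is $C^2$ in $(v,t,y',O')$. The implicit function theorem continues the critical point. By \eqref{eq-flux} and uniqueness, the continuation is the critical point attached to $(y',O')$ whenever $y'\in\mathcal A$. So $\mathcal V$ is continuous, and in the interior its derivative is given by \eqref{eq-flux}. As $D\Psi_t$ is invertible, the fields $Y_i$ arising from variations of $(y,O)$ are arbitrary. This proves (iii).

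For (ii), let $\mathsf D=\int(1-u_*)\rho_y\geq0$. Then $\mathsf D=\int(1-u_*)(\rho_y-\rho_*)\le C\|\varsigma_y\|_{-1}$, because both densities vanish near $\partial\Omega$. Since $\int\rho_y=\int\rho_*+o(1)$ and $\frac12\le e'\le2$,
\begin{gather*}
-2\mathsf D-o(1)\le\int\rho_ye(u_*)-e(1)\int\rho_*\le-\tfrac12\mathsf D+o(1),\\
\langle\varsigma_y,u_*\rangle=\int\big(e'(u_*)u_*-1\big)\rho_y+o(1)=O(\mathsf D)+o(1).
\end{gather*}
Lemma \ref{lem-crit} gives the lower bound in (ii) at once. With \eqref{eq-Schur} and \eqref{eq-Linv} it also gives
\[
\mathcal V\le\mathcal V_*-\tfrac12\mathsf D+C\mathsf D^2-\big(c-C\gamma-C\varpi(\gamma)\big)\|\varsigma_y\|_{-1}^2+o(1).
\]
This is the upper bound if $\gamma$ is small.
\end{proof}

We next estimate $w$ at the scale $r$. Fix a smooth radial probability density $\varphi$ supported in $B_1$, and put
\[
\varphi_r=r^{-6}\varphi(\cdot/r),\qquad\bar w=\varphi_r*w,\qquad\bar s=\max_{\{d\ge1/2\}}\bar w.
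\]
Note that $\bar w(x_i)=w_i$, because $w$ is harmonic in $B_i$.

\begin{prop}\label{prop-field}
Consider a sequence of admissible configurations with $\|\varsigma_y\|_{-1}\to0$ as $k\to\infty$. Then, for large $k$:
\begin{enumerate}[\rm(i)]
\item $|\bar w(x)-u_*(x)|+[w-u_*(x)]_{B_{3r}(x)}\to0$ uniformly on $\{d\ge1/2\}$;
\item $[w-\bar s]_{B_{3r}(x)}\le C\big(\bar s-\bar w(x)+r^2\big)$ on $\{d\ge3/4\}$;
\item $\Delta\bar w\ge-C_0+q\sum_je'(w_j)\,\varphi_r*\mathsf s_{x_j}$ on $\{d\ge1/2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By the Hahn--Banach theorem and $q\sim r^6$, the equation for $w$ can be written as
\begin{equation}\label{eq-w}
\int_\Omega\nabla w\cdot\nabla v=\int_\Omega f\,\pi v,\qquad f=g(w)-\sum_j\Big(\frac{q\,e'(w_j)}{|B|}+f_j\Big)\one_{B_j},
\end{equation}
where $\fint_{B_j}|f_j|^{3/2}=o(1)$. Hence $w=\pi\tilde w$, where $\tilde w\in H^1_0(\Omega)$ solves $-\Delta\tilde w=f$. In each $B_j$ the difference $\tilde w-w$ solves the same equation with zero boundary values. So $|w|\le2\,\Gamma*|f|$.

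Extend all functions by zero, and put
\[
w^\sharp(x)=[w]_{B_r(x)},\qquad f^\sharp(x)=\Big(\fint_{B_r(x)}|f|^{3/2}\Big)^{2/3}.
\]
Then $f^\sharp\le C(1+(w^\sharp)^2)$, and both functions vanish outside a fixed bounded set. We claim that $w^\sharp\le C\,\Gamma*f^\sharp$. By the Hardy--Littlewood--Sobolev inequality, the part of $f$ in $B_{4r}(x)$ contributes to $w^\sharp(x)$ at most
\[
Cr^{-2}\|f\|_{L^{3/2}(B_{4r}(x))}\le Cr^2\fint_{B_{5r}(x)}f^\sharp.
\]
For the rest of $f$, the kernel varies by a bounded factor on each ball of radius $r$, and the claim follows from Fubini's theorem.

Let $w^\flat=(w^\sharp-1)_+$. Then $\|w^\flat\|_3\le\|w-u_*\|_3\to0$ and $(w^\sharp)^2\le1+2w^\flat w^\sharp$. Therefore
\[
\|w^\sharp\|_{12}\le C+C\|w^\flat\|_3\|w^\sharp\|_{12}.
\]
The left side is finite for each $k$, so it is bounded. Using the claim once more, we get $w^\sharp+f^\sharp\le C$ everywhere.

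Let $d(x)\ge1/4$. By Sobolev's inequality and the bound on $f^\sharp$, there is a harmonic function $H$ on $B_{10r}(x)$ with
\begin{equation}\label{eq-H}
[w-H]_{B_{10r}(x)}\le Cr^2,\qquad\text{and hence}\qquad|\bar w-H|\le Cr^2\ \text{ on }B_{9r}(x).
\end{equation}
Testing \eqref{eq-w} with $\varphi_r^x=\varphi_r(\cdot-x)$ gives $-\Delta\bar w(x)=\int f\,\pi\varphi_r^x$. The function $\pi\varphi_r^x$ is supported in $B_{3r}(x)$ and takes values in $[0,C_0r^{-6}]$. So $|\Delta\bar w|\le C$ on $\{d\geq1/4\}$. Since $\bar w\to u_*$ in $L^2$, interior estimates and \eqref{eq-H} give (i).

If $d(x)\ge3/4$, the harmonic function $\bar s+Cr^2-H$ is nonnegative on $B_{9r}(x)$. Harnack's inequality and \eqref{eq-H} give (ii). Finally, (i) shows that $\int|g(w)|\,\pi\varphi_r^x\le C_0$. The terms $f_j$ contribute $o(1)$, and $\fint_{B_j}\pi\varphi_r^x=(\varphi_r*\mathsf s_{x_j})(x)$. This proves (iii).
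\end{proof}

\section{Completion of the proofs of the main theorems}

Points of the lattice $10r\mathbb Z^6$, each carrying the charge $q$, have density $(10\delta)^{-6}$. We take $\delta$ so small that this exceeds $4\ge2g(1)$. We can then choose $M$ such points in $\{d\ge1\}$ so that $\rho_y\rightharpoonup\rho_*$ weakly in $L^2$ as $k\to\infty$, which gives $\|\varsigma_y\|_{-1}\to0$. In particular $\mathcal A\ne\emptyset$ for large $k$.

From now on $(y,O)$ is a maximum point of $\mathcal V$ on $\mathcal A\times SO(6)^M$, and $w$, $t$ and $x_i=\Psi_t(y_i)$ are attached to it. Comparing with the lattice configuration and using Proposition \ref{prop-reduction}(i) and (ii), we obtain
\begin{equation}\label{eq-conv}
\|\varsigma_y\|_{-1}+\|w-u_*\|+|t|\to0.
\end{equation}
So Proposition \ref{prop-field} applies.

\begin{lem}\label{lem-interior}
If $\delta$ is a sufficiently small absolute constant, then $y$ lies in the interior of $\mathcal A$ for large $k$, and $\max_i[h_i(w)-1]\to0$.
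\end{lem}

\begin{proof}
Choose $\bar x\in\{d\ge1/2\}$ with $\bar w(\bar x)=\bar s$. By Proposition \ref{prop-field}(i) we have $\bar s\to1$ and $u_*(\bar x)\to1$. So $d(\bar x)>1$ for large $k$. Put $\mathsf d_i=\bar s-w_i\ge0$, and recall that $qr^{-4}=\delta^{-6}r^2$.

\smallskip\noindent\emph{Step 1. A close neighbor lowers the field.}
Let $d(x)\ge1$. Green's formula on $B_{100r}(x)$ and Proposition \ref{prop-field}(iii) give
\begin{equation}\label{eq-Green}
\bar s-\bar w(x)\ge\fint_{\partial B_{100r}(x)}\bar w-\bar w(x)\ge-C_0r^2+q\sum_je'(w_j)\mathcal N_j(x),
\end{equation}
where
\[
\mathcal N_j(x)=\int\big(\Gamma(x-\xi)-\Gamma(100r)\big)_+(\varphi_r*\mathsf s_{x_j})(\xi)\,d\xi\ge0.
\]
If $|x-x_j|\le20r$, then $\mathcal N_j(x)\ge\Gamma(22r)-\Gamma(100r)$. By Newton's theorem, $\mathcal N_j(x_j)=\Gamma(r)-\Gamma(100r)$. Define the absolute constant $c_0>0$ by $c_0r^{-4}=\frac12\Gamma(22r)-\frac52\Gamma(100r)$.

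Taking $x=\bar x$ in \eqref{eq-Green}, we see that $|\bar x-x_j|>20r$ for all $j$ if $\delta$ is small. Taking $x=x_i$, we see that
\begin{equation}\label{eq-lower}
\mathsf d_i\ge q\,e'(w_i)\Gamma(r)+(c_0\delta^{-6}-C_0)r^2\qquad\text{if }|x_i-x_j|\le20r\text{ for some }j\ne i.
\end{equation}

\smallskip\noindent\emph{Step 2. Moving one cluster.}
Fix $i$. Let $y'$ be obtained from $y$ by replacing $y_i$ with $\Psi_t^{-1}(\bar x)$, and keep $O$ unchanged. By Step 1 and \eqref{eq-conv}, the new point is at distance at least $19r$ from all the $y_j$. Moreover $\|\varsigma_{y'}-\varsigma_y\|_{-1}\le Cqr^{-2}\to0$. So $y'\in\mathcal A$, and the $M+1$ points form a common frame for $y$ and $y'$.

In this frame $\mathcal F_{y'}-\mathcal F_y$ does not depend on $t$, because $\tilde\Psi_t$ is a translation on the two balls involved. Let $B'=B_r(\bar x)$, let $\pi'$ be the harmonic replacement in $B'$, and put $h'=(\pi'w)(\bar x+O_i\,\cdot)$ and $w'=h'(0)$. In terms of $w=v\circ\tilde\Psi_t^{-1}$,
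\begin{equation}\label{eq-diff}
\begin{split}
\mathcal F_{y'}-\mathcal F_y={}&q\big(e(w')-e(w_i)\big)+q\big(\tilde{\mathcal E}(h')-\tilde{\mathcal E}(h_i(w))\big)\\
&+\int_{B'}\big(F(w)-F(\pi'w)\big)-\int_{B_i}\big(F(w)-F(\pi w)\big).
\end{split}
\end{equation}

We evaluate this at the critical point $(v,t)$ of $\mathcal F_y$. The last integral vanishes. In $B'$ we have $-\Delta w=g(w)$, and $[w]_{B'}\le2$ by Proposition \ref{prop-field}(i). Hence $[w-\pi'w]_{B'}\le C_0r^2$ and $|w'-\bar s|\le C_0r^2$. The integral over $B'$ is therefore at most $C_0r^8\le C_0qr^2$ in absolute value. Proposition \ref{prop-field}(ii) gives $[h'-h_i(w)]\le C(\mathsf d_i+r^2)$. Consequently
\begin{equation}\label{eq-value}
\mathcal F_{y'}(v,t)-\mathcal V(y,O)\ge q\big(e(\bar s)-e(w_i)-o(1)\mathsf d_i-C_0r^2\big).
\end{equation}

The gradient $p=\nabla\mathcal F_{y'}(v,t)$ is the gradient of \eqref{eq-diff}. Its $t$-component is zero, and its $v$-component is supported in two closed balls of radius $r$. Up to translating these balls, the first term of \eqref{eq-diff} contributes $q(e'(w')\mathsf s_{\bar x}-e'(w_i)\mathsf s_{x_i})$. By Sobolev's inequality, the other terms contribute at most $C_0r^4$ in $H^{-1}$. The Green function of $\Omega$ lies between $0$ and $\Gamma$, and $\iint\Gamma(\xi-\xi')\,d\mathsf s_x(\xi)\,d\mathsf s_x(\xi')=\Gamma(r)$. Hence
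\begin{equation}\label{eq-grad}
\|p\|^2\le q^2\Gamma(r)\big(e'(w')^2+e'(w_i)^2\big)+C_0qr^2\le Cr^8.
\end{equation}
The functionals $r^{-4}p$ are bounded and are supported in two shrinking balls, so they tend weakly to zero. Since $\mathsf A^{-1}-\mathrm{Id}$ is compact, $\langle\mathsf A^{-1}p,p\rangle=\|p\|^2+o(r^8)$.

By Lemma \ref{lem-hessian} and \eqref{eq-conv}, we may apply Lemma \ref{lem-crit} to $\mathcal F_{y'}$ on the ball of radius $r$ about $(v,t)$, with $\theta=o(1)$. It gives
\[
\mathcal V(y',O)=\mathcal F_{y'}(v,t)-\tfrac12\|p\|^2+o(r^8).
\]
But $\mathcal V(y',O)\le\mathcal V(y,O)$. So \eqref{eq-value} and \eqref{eq-grad} imply
\begin{equation}\label{eq-upper}
e(\bar s)-e(w_i)\le o(1)\mathsf d_i+\tfrac12q\,\Gamma(r)\big(e'(w')^2+e'(w_i)^2\big)+C_0r^2.
\end{equation}

\smallskip\noindent\emph{Step 3. Conclusion.}
Since $e'\ge\frac12$, inequality \eqref{eq-upper} shows first that $\mathsf d_i\le Cr^2$ for all $i$. Thus $w_i$, $w'$ and $\bar s$ all tend to $1$, and $e'=1+o(1)$ between them. Inserting this in \eqref{eq-upper}, we get
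\[
\mathsf d_i\le q\,\Gamma(r)+C_0r^2
\]
for large $k$. We fix $\delta$ so small that $c_0\delta^{-6}$ exceeds, by at least $1$, the sum of the absolute constants in this inequality and in \eqref{eq-lower}. The two inequalities are then incompatible for large $k$. Hence $|x_i-x_j|>20r$, and so $|y_i-y_j|>10r$, for all $i\ne j$.

By Proposition \ref{prop-field}(i) we have $u_*(x_i)\to1$ and $[h_i(w)-1]\to0$, uniformly in $i$. Since $K$ is a compact subset of $\{d>1\}$ and $t\to0$, it follows that $d(y_i)>1$. Finally $\|\varsigma_y\|_{-1}<\gamma$ by \eqref{eq-conv}. So all the inequalities defining $\mathcal A$ are strict.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
By Lemma \ref{lem-interior}, for large $k$ we have $\tilde{\mathcal E}=\mathcal E$ near each $h_i=h_i(w)$. Let $\omega_i$ and $\ell_i$ be the functions $\omega[h_i]$ and $\ell[h_i]$, carried to $B_i$ by $\xi\mapsto x_i+O_i\xi$ and extended by zero. Put
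\[
u_k=w+\sum_i\omega_i.
\]
We claim that
\begin{equation}\label{eq-final}
-\Delta u_k=g(u_k)+\sum_i\ell_i\qquad\text{in }\Omega.
\end{equation}
For test functions in $H^1_0(B_i)$ this is Proposition \ref{prop-cluster}(i). If $v=\pi v$, then the criticality of $w$ and Proposition \ref{prop-cluster}(ii) give
\begin{align*}
\int_\Omega\nabla u_k\cdot\nabla v=\int_\Omega\nabla w\cdot\nabla v&=\int_\Omega g(w)v-\sum_iD\mathcal G(h_i)h_i(v)\\
&=\int_\Omega\Big(g(u_k)+\sum_i\ell_i\Big)v.
\end{align*}
This proves \eqref{eq-final}. By \cite{BK} and Schauder theory, $u_k\in C^2(\overline\Omega)$.

It follows from \eqref{eq-final} that $\dv\mathbb T(u_k)=-\sum_i\ell_i\nabla u_k$. Since $u_k=w$ near $\partial B_{2r}(x_i)$, every Killing field $Y$ satisfies
\[
\int_{B_i}\ell_i\,Y\cdot\nabla u_k=-\mathfrak f_i(Y).
\]
The right side vanishes by Lemma \ref{lem-interior} and Proposition \ref{prop-reduction}(iii). So $\ell_i=0$ for every $i$, by Proposition \ref{prop-cluster}(iii). Thus $u_k$ is a classical solution of \eqref{eq-BN}, and it changes sign.

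By \eqref{eq-split} we have $I(u_k)=M\mathsf b_k+O(1)\sim k^5$, and therefore $\|u_k\|\to\infty$. The $\omega_i$ have disjoint supports, so Proposition \ref{prop-cluster}(i) gives
\[
\|u_k-w\|_2^2\le CMk^{-4}\le C,\qquad\|u_k-w\|_1\le M\cdot o(k^{-4})\to0.
\]
Together with \eqref{eq-conv}, this shows that $u_k\rightharpoonup u_*$ in $L^2(\Omega)$. Undoing the scaling of Section 2.1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply Theorem \ref{thm-limit} with any sufficiently large $m$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-model}}

Let $l$ run over the nonzero integers in $(-k/2,k/2]$, and put
\[
S_l=\sin\frac{\pi l}k,\qquad C_l=\cos\frac{\pi l}k,\qquad p_l=Q_*S_l^{-4}.
\]
Then $\sum_lp_l=1$ and $p_l\le Cl^{-4}$, and $p_l\to45\pi^{-4}l^{-4}$ as $k\to\infty$. In particular
\begin{equation}\label{eq-p1}
p_1+p_{-1}\to90/\pi^4>0.9239.
\end{equation}
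Set
\[
\tilde b_{jl}=\frac{b_{j+l}-b_j}{2S_l},\qquad\tilde c_{jl}=\frac{c_{j+l}-c_j}{2S_l},\qquad s_j=\sqrt{1-|c_j|^2},\qquad G_{jl}=\frac{D_{j,j+l}^2}{S_l^2}.
\]
A direct computation gives
\begin{gather*}
\Phi=\sum_j(1+a_j)-\frac12\sum_{j,l}p_l(1+a_j)(1+a_{j+l})G_{jl}^{-2},\\
G_{jl}=s_js_{j+l}\Big(\cos(S_l\tilde b_{jl})+C_l\frac{\sin(S_l\tilde b_{jl})}{S_l}\Big)^2+|\tilde c_{jl}|^2+\Big(\frac{\tilde c_{jl}\cdot(c_j+c_{j+l})}{s_j+s_{j+l}}\Big)^2,
\end{gather*}
and $\Phi^0=\sum_lp_l(1+a_0)(1+a_l)G_{0l}^{-2}$. Each summand is $p_l$ times a smooth function of $(a_j,a_{j+l},\tilde b_{jl},\tilde c_{jl},c_j,c_{j+l})$, whose derivatives are uniformly bounded near $0$. These variables are linear in $z$, and for each $l$ their $\ell^2$ norm in $j$ is at most $C\|z\|$. This proves the bounds on the derivatives. Also $\nabla\Phi(0)=0$, because $\sum_lp_l=1$ and $\sum_j\tilde b_{jl}=0$.

The quadratic part of $\Phi$ at $0$ is $\mathcal B_1(c)-\frac12\mathcal B_2(a,b)$, where
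\begin{align*}
\mathcal B_1&=\sum_{j,l}p_l|\tilde c_{jl}|^2-\sum_j|c_j|^2,\\
\mathcal B_2&=\sum_{j,l}p_l\Big(a_ja_{j+l}-4C_l(a_j+a_{j+l})\tilde b_{jl}+(10C_l^2+2S_l^2)\tilde b_{jl}^2\Big).
\end{align*}
We use the unitary discrete Fourier transform, with frequencies $n\in(-k/2,k/2]$.

The multiplier of $\mathcal B_1$ is $\sum_lp_lS_l^{-2}\sin^2(\pi nl/k)-1$. It equals $-1$ for $n=0$ and $0$ for $n=\pm1$. For $|n|\ge2$ it lies between $0.9\,S_n^2/S_1^2-1\ge cn^2$ and $Cn^2$. By \eqref{eq-gauge}, the coefficients $\hat c_{\pm1}$ are determined by the others, and $|\hat c_{\pm1}|\le C\sum_{n\ne\pm1}|\hat c_n|$. Hence the $c$-part of $\|z\|^2$ is uniformly equivalent to $\sum_{n\ne\pm1}(1+n^2)|\hat c_n|^2$, and the remaining coefficients are free. So $\mathcal B_1$ is uniformly nondegenerate.

In $\mathcal B_2$ the variable $b$ matters only modulo constants, and the frequency $0$ contributes $|\hat a_0|^2$. For $n\ne0$ put
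\[
\theta=\frac{2\pi n}k,\qquad\hat\beta=\mathrm i\,\frac{\sin(\theta/2)}{S_1}\,\hat b_n,\qquad t_l=\frac{S_1\sin(l\theta/2)}{S_l\sin(\theta/2)}.
\]
The $(a,b)$-part of $\|z\|^2$ is uniformly equivalent to the sum over all frequencies of $|\hat a_n|^2+|\hat\beta|^2$. The frequency $n$ contributes to $\mathcal B_2$ the form
\[
\sum_lp_l\Big(\cos(l\theta)|\hat a_n|^2-8C_lt_l\cos\tfrac{l\theta}2\,\operatorname{Re}\big(\hat a_n\overline{\hat\beta}\big)+(10C_l^2+2S_l^2)t_l^2|\hat\beta|^2\Big).
\]
Here $t_{\pm1}=1$ and $|t_l|\le|l|S_1/|S_l|\le\pi/2$, and the middle quantity tends to $1$ for each fixed $l$. So this form is given by a bounded real symmetric $2\times2$ matrix.

By \eqref{eq-p1}, its value at $(\hat a_n,\hat\beta)=(0,1)$ is at least $9$ for large $k$. At $(1,\frac25\cos\frac\theta2)$, the bracket equals $\frac25\cos^2\frac\theta2-1+o(1)\le-0.6+o(1)$ for $l=\pm1$. For every other fixed $l$ it is at most $1+3.2+1.6+o(1)$. By dominated convergence the value of the form at this vector is, uniformly in $\theta$, at most
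\[
-0.6\cdot0.9239+5.8\cdot0.0761+o(1)<-0.1.
\]
The two test vectors form a unimodular basis. So the determinant of the matrix is at most $-0.9$, and its inverse is uniformly bounded. This proves the lemma. \qed

\section{Proof of Lemma \ref{lem-linear}}

For $\mathsf X=(\phi,\alpha)\in H^1_0(B)\times(\R^7)^k$ define self-adjoint operators $N_j$ by
\[
\langle N_j\mathsf X,\mathsf X\rangle=2\int_BU_j\phi^2+2\alpha_j\cdot\int_B\eta_j\phi+|\alpha_j|^2.
\]
Then $\|N_j\|\le C$, and $\mathcal Q$ is the form of $\mathrm{Id}-\sum_jN_j$.

We first check that $\|(\mathrm{Id}-N_j)^{-1}\|\le C$. This operator is the identity on the $\alpha_i$ with $i\ne j$, so only $(\phi,\alpha_j)$ matters. Suppose that there are unit vectors whose images tend to zero as $k\to\infty$. Rescale so that $U_j$ becomes $U$. The rescaled balls exhaust $\R^6$, and a weak limit satisfies
\[
-\Delta\phi-2U\phi=\alpha_j\cdot\eta,\qquad\int\eta\phi=0.
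\]
Testing with the $Z_a$ gives $\alpha_j=0$. Then $\phi$ is a combination of the $Z_a$, and the constraint gives $\phi=0$. The form $\int U\phi^2$ is weakly continuous on $D^{1,2}(\R^6)$. So the vectors converge strongly to zero, which is a contradiction.

The first component of $N_j\mathsf X$ is the Dirichlet Green potential of $2U_j\phi+\alpha_j\cdot\eta_j$, and this function is bounded in absolute value by $U_j(2|\phi|+C|\alpha_j|U_j)$. The second component is supported on the index $j$. So Lemma \ref{lem-two}(iii) gives $\|N_iN_j\|\le C\epsilon_{ij}^{1/2}$ for $i\ne j$. Put
\[
N_j'=(\mathrm{Id}-N_j)^{-1}-\mathrm{Id}=N_j(\mathrm{Id}-N_j)^{-1}=(\mathrm{Id}-N_j)^{-1}N_j.
\]
Then also $\|N_iN_j'\|+\|N_i'N_j'\|\le C\epsilon_{ij}^{1/2}$. By \eqref{eq-sizes},
\[
\max_i\sum_{j\ne i}\epsilon_{ij}^{1/4}\le C,\qquad\sum_{i\ne j}\epsilon_{ij}^{1/2}\le Ck^{-1}.
\]
The Cotlar--Stein lemma \cite[Chapter VII]{St} states that self-adjoint operators $T_j$ satisfy $\|\sum_jT_j\|\le\max_i\sum_j\|T_iT_j\|^{1/2}$. Hence $\|\sum_jN_j\|+\|\sum_jN_j'\|\le C$. Taking $\alpha=0$, we obtain the first assertion of the lemma. Finally,
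\[
\Big(\mathrm{Id}-\sum_iN_i\Big)\Big(\mathrm{Id}+\sum_jN_j'\Big)=\mathrm{Id}-\sum_{i\ne j}N_iN_j'=\mathrm{Id}+O(k^{-1}).
\]
So the self-adjoint operator $\mathrm{Id}-\sum_iN_i$ has a uniformly bounded right inverse, which is then its inverse. \qed

\begin{thebibliography}{99}

\bibitem{ABP} F. V. Atkinson, H. Brezis and L. A. Peletier, \emph{Nodal solutions of elliptic equations with critical Sobolev exponents}, J. Differential Equations 85 (1990), 151--170.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979), 137--151.

\bibitem{BN} H. Brezis and L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.

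\bibitem{CPY} D. Cao, S. Peng and S. Yan, \emph{Infinitely many solutions for $p$-Laplacian equation involving critical Sobolev growth}, J. Funct. Anal. 262 (2012), 2861--2902.

\bibitem{CFP} A. Capozzi, D. Fortunato and G. Palmieri, \emph{An existence result for nonlinear elliptic problems involving critical Sobolev exponent}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 463--470.

\bibitem{CPS} G. Cerami, D. Passaseo and S. Solimini, \emph{Infinitely many positive solutions to some scalar field equations with nonsymmetric coefficients}, Comm. Pure Appl. Math. 66 (2013), 372--413.

\bibitem{CS} W. Choi and J. Seok, \emph{Infinitely many solutions for semilinear nonlocal elliptic equations under noncompact settings}, arXiv preprint, 2014.

\bibitem{ChS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

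\bibitem{CW} M. Clapp and T. Weth, \emph{Multiple solutions for the Brezis--Nirenberg problem}, Adv. Differential Equations 10 (2005), 463--480.

\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard and A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011), 2568--2597.

\bibitem{DS} G. Devillanova and S. Solimini, \emph{Concentration estimates and multiple solutions to elliptic problems at critical growth}, Adv. Differential Equations 7 (2002), 1257--1280.

\bibitem{DS2} G. Devillanova and S. Solimini, \emph{A multiplicity result for elliptic equations at critical growth in low dimension}, Commun. Contemp. Math. 5 (2003), 171--177.

\bibitem{FJ} D. Fortunato and E. Jannelli, \emph{Infinitely many solutions for some nonlinear elliptic problems in symmetrical domains}, Proc. Roy. Soc. Edinburgh Sect. A 105 (1987), 205--213.

\bibitem{HLWW} R. He, X. Liu, J. Wei and Y. Wu, \emph{A refined blow-up analysis of the Brezis--Nirenberg equation and its application: the one-bubble case for $N\ge4$}, arXiv:2607.11132.

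\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.

\bibitem{LVWW} F. Li, G. Vaira, J. Wei and Y. Wu, \emph{On Brezis--Nirenberg problems: open questions and new results in dimension six}, arXiv:2509.19863.

\bibitem{MW} M. Musso and J. Wei, \emph{Nondegeneracy of nodal solutions to the critical Yamabe problem}, Comm. Math. Phys. 340 (2015), 1049--1107.

\bibitem{NPW} S. L. N. Neves, A. Pistoia and W. Wang, \emph{New nodal blow-up profiles for the Brezis--Nirenberg problem}, arXiv:2612.31298.

\bibitem{PV} A. Pistoia and G. Vaira, \emph{Nodal solutions of the Brezis--Nirenberg problem in dimension 6}, arXiv:2010.09026.

\bibitem{Re} O. Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990), 1--52.

\bibitem{Ro} N. Rougerie, \emph{The classical Jellium and the Laughlin phase}, arXiv:2203.06952.

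\bibitem{SS} E. Sandier and S. Serfaty, \emph{A rigorous derivation of a free-boundary problem arising in superconductivity}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 561--592.

\bibitem{SZ} M. Schechter and W. Zou, \emph{On the Br\'ezis--Nirenberg problem}, Arch. Ration. Mech. Anal. 197 (2010), 337--356.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{SWY} L. Sun, J. Wei and W. Yang, \emph{On Brezis' first open problem: a complete solution}, arXiv:2503.06904.

\bibitem{WY} J. Wei and S. Yan, \emph{Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$}, J. Funct. Anal. 258 (2010), 3048--3081.

\end{thebibliography}

\end{document}
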